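# Hyperbolic origami surfaces of genus $g$ with $O(g^{2/3})$ vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct hyperbolic origami surfaces of every genus $g\ge 33$ with at most $212\,g^{2/3}$ vertices. The best previous bound was $5g+3$. Even for polyhedral surfaces with no angle condition, the best previous bound was $O(g/\log g)$. We first construct embedded triangulated surfaces with $n$ vertices, all on a sphere, and genus of order $n^{3/2}$. We then show that any surface inscribed in a sphere can be turned into a hyperbolic origami surface by adding $O(n)$ vertices and handles. The proofs use no computer calculations.

## 1. Introduction

We use the Klein model, so $\mathbb H^3$ is the open unit ball and geodesic triangles are Euclidean triangles. A *polyhedral surface* is a finite geometric simplicial complex in $\mathbb R^3$ that is a closed connected surface. In particular it is embedded, hence orientable. It is *inscribed* if its vertices lie on the unit sphere.

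A *hyperbolic origami surface* is a polyhedral surface in $\mathbb H^3$ whose hyperbolic angles sum to $2\pi$ at every vertex. Equivalently, it is a geodesically triangulated closed hyperbolic surface, embedded in $\mathbb H^3$ isometrically on each triangle. Let $V(g)$ be the least number of vertices of such a surface of genus $g$.

**Previous results.** Following Schwartz's work on paper tori [S], Zou [Zo] proved that $V(2)=10$. Rajwani [R] proved that $V(g)\le 5g+3$ for all $g\ge2$. Both proofs are computer-assisted. Heawood's inequality gives $V(g)\ge(7+\sqrt{1+48g})/2$.

Without the angle condition, the largest genus known for polyhedral surfaces with $n$ vertices has been of order $n\log n$, due to McMullen, Schulz and Wills [MSW] in 1983. Ziegler [Zi] gave another construction and asked whether this order can be improved. To our knowledge, no family with genus of order $n^\alpha$, $\alpha>1$, was known; see also [JJST, §5.2].

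**New results.**

**Theorem 1.** For every $g\ge33$ we have $V(g)\le 212\,g^{2/3}$.

**Theorem 2.** For every $s\ge1$ there is an inscribed polyhedral surface with $11s^2$ vertices and genus $2s^3-3s^2+1$.

**Theorem 3.** Suppose there is an inscribed polyhedral surface with $n$ vertices and genus $g_0$. Then for every $g\ge g_0+3n$ there is a hyperbolic origami surface of genus $g$ with exactly $10(g-g_0)-5n$ vertices.

*Proof of Theorem 1 from Theorems 2 and 3.* Put $n=11s^2$, $g_0=2s^3-3s^2+1$ and
$$G(s)=g_0+3n=2s^3+30s^2+1.$$
Since $G(1)=33$, we can choose $s\geq1$ with $G(s)\le g<G(s+1)$. Then $g-G(s)\le 6s^2+66s+31$, so
$$V(g)\le 25n+10\bigl(g-G(s)\bigr)\le 335s^2+660s+310\le335(s+1)^2 .$$
Finally, $2(s+1)^3\le G(s)\le g$ and $335\cdot2^{-2/3}<212$. ∎

We have not optimized the constant. Theorem 1 beats $5g+3$ for all $g\ge77{,}000$, while for small $g$ Rajwani's bound is better. In §6 we also observe that $V(3)\le12$, where [R] gives $18$. The true order of $V(g)$, between $g^{1/2}$ and $g^{2/3}$, remains open.

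The use of the Klein model and of the Jacobian of the angle sums follows [S, Zo]. Folding a surface by reflecting part of it in a plane is a classical device. The exponent $3/2$ also occurs in Károlyi and Solymosi's construction [KS] of triangles that meet only at vertices, but those triangles do not form a surface.

## 2. Two elementary facts

**Stability.** Two nondegenerate simplices meet exactly in the face spanned by their common vertices if and only if some affine function vanishes at the common vertices, is positive at the other vertices of the first, and is negative at the other vertices of the second. This condition persists under small motions of the vertices. In particular, an embedded complex stays embedded under small perturbations.

**Variation of angles.** The hyperbolic angle of a nondegenerate triangle at a vertex in the open ball is a smooth function of the three vertices. This remains true when the other two vertices are on or outside the sphere. We write $\theta_r$ for the angle sum at a vertex $r$.

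Suppose the faces at $r\in\mathbb H^3$ are convex planar polygons, triangulated by diagonals, and that each side at $r$ lies in two of these polygons. We allow ideal vertices other than $r$, and an angle $\pi$ at $r$. For a side $e$ at $r$, let $\ell_e\in(0,\infty]$ be its length. Let $\nu_e,\nu_e'$ be its inward unit normals at $r$ within the two polygons.

**Lemma 4.** Move $r$ with velocity $\delta$, keeping the other vertices fixed, and put $\kappa_e=\langle\delta,\nu_e+\nu'_e\rangle$. Then
$$\dot\theta_r=\sum_e\kappa_e\coth\ell_e,\qquad \dot\theta_{r'}=-\frac{\kappa_e}{\sinh\ell_e}\quad\text{for each side }e=rr'.$$
All other angle sums have derivative zero.

*Proof.* Consider one polygon. The component of $\delta$ normal to its plane has no first-order effect on the angles of its triangles, by reflection symmetry in that plane.

Under a motion within the plane it remains a planar polygon, so only its angles at $r$ and at the two adjacent vertices change. The side $e$ rotates inward about its other end at rate $\langle\delta,\nu_e\rangle/\sinh\ell_e$. Its direction at $r$ turns outward, relative to a parallel frame, at rate $\langle\delta,\nu_e\rangle\coth\ell_e$. Now sum over the polygons. ∎

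## 3. Inscribed surfaces of high genus

In this section we prove Theorem 2. The surface will be the boundary of a triangulated solid, described by a pattern of squares and small boxes in the plane.

### 3.1 Squares and boxes

Take the $s^2$ axis-parallel *squares* of side $2$ with centres
$$(T,\lambda)=\bigl(1+2(u+v),\;1+2(u-v)\bigr),\qquad u,v\in\{0,\dots,s-1\}.$$
They are the black squares in a diamond-shaped part of a chessboard. Their *corners* have the form $(2k,2j)$ with $0\le k\le 2s-1$ and $1-s\le j\le s$. We use two properties.

**(Q1)** If a square has corner $(2k,2j)$ and centre $(2k+\sigma,2j+\tau)$, where $\sigma,\tau=\pm1$, then $\sigma\tau=(-1)^{k+j}$. Thus a corner belongs either to one square or to two squares in opposite quadrants.

This follows from $T+\lambda\equiv2\pmod 4$.

**(Q2)** On each of the $2s$ vertical and $2s$ horizontal lines through the corners, the sides of squares tile a single segment.

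For the vertical line at $2k$, the relevant squares have $u+v\in\{k-1,k\}$, and their values of $u-v$ are distinct consecutive integers. The horizontal case is symmetric.

Put $\eta=1/(100s)$ and $\varepsilon=\eta/(6s)$. Define intervals on the first and second coordinate axes, respectively, by
$$B_{k,i}=2k+(-1)^k\varepsilon\,[2i,2i+1],\qquad C_{j,m}=2j-(-1)^j\varepsilon\,[2m,2m+1].$$
At each corner $(2k,2j)$ place the $s$ *boxes*
$$B_{k,i}\times C_{j,m},\qquad 1\le i\le s,\qquad m=\begin{cases}i,& j\text{ even},\\ i+k,& j\text{ odd}.\end{cases}\tag{1}$$
From now on, an *interval* is a factor of one of these boxes. Distinct intervals on the same axis are disjoint. Since $m\le3s-1$, every box is within $\eta$ of its corner. All distances in this plane are taken in the maximum norm.

Let $Q$ be a square at this corner, with signs $\sigma,\tau$ as in (Q1). The *$Q$-front* of a box at this corner is the set of its points $(t,\xi)$ at which $\sigma t$ or $\tau\xi$ is maximal. It is the union of the two sides facing the centre of $Q$.

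**(Q3)** If $(t,\xi)$ is on the $Q$-front of a box, then no box at the same corner contains a point $(t',\xi')$ with both $\sigma(t'-t)>0$ and $\tau(\xi'-\xi)>0$.

For the same box this is the definition of the front. For a different box, the product of these two numbers has sign $-\sigma\tau(-1)^{k+j}=-1$.

Let $K$ be the abstract 2-complex whose vertices are the squares and the intervals, with a triangle $\{Q,B,C\}$ whenever $B\times C$ is a box at a corner of $Q$.

**Lemma 5.** There are $5s^2$ intervals. The complex $K$ is connected and has $4s^3$ triangles, and the link of each of its vertices is a path.

*Proof.* Each square lies in $4s$ triangles. There are $2s^2$ intervals $B$. An even $j$ has $s$ intervals $C_{j,m}$. An odd $j$ has $s+d$ of them, where $d$ is the number of sides of squares on its line. Each square has exactly one horizontal side with odd $j$, so there are $2s^2+s^2$ intervals $C$.

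Let $Q$ have vertical sides indexed by $k,k+1$, and horizontal sides indexed by $j_0$ (even) and $j_1$ (odd). Its link is the concatenation, for $i=1,\dots,s$, of the paths
$$C_{j_1,k+i},\quad B_{k,i},\quad C_{j_0,i},\quad B_{k+1,i},\quad C_{j_1,k+i+1}.$$
This is a single path. (Without the shift in (1), the link would be $s$ disjoint cycles.)

An interval occurs in at most one box at each corner of its line, and the corners where it occurs are consecutive. Indeed, it occurs at all of them unless it is $C_{j,m}$ with $j$ odd, in which case the condition is $1\le m-k\le s$. Its link has one interval for each such corner, joined to the squares at that corner. By (Q2) this is a path.

Finally, each square is adjacent to all the $B$'s on its two vertical lines, consecutive vertical lines share a square, and every $C$ is adjacent to a square. So $K$ is connected. ∎

### 3.2 The solid

Define an abstract 3-complex $M$ whose vertices are the squares and the endpoints of the intervals. It has $11s^2$ vertices. For each triangle $\{Q,B,C\}$ of $K$, call the endpoints $b,b'$ and $c,c'$, where $b$ and $c$ are nearer to the corresponding coordinates of the centre of $Q$. Include in $M$ the tetrahedra
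$$[b,b',c,c'],\qquad [Q,b,b',c],\qquad [Q,b,c,c'].\tag{2}$$
The first of these depends only on the box.

**Lemma 6.** $M$ is a 3-manifold with boundary. Its boundary is connected, contains all the vertices, and has genus $2s^3-3s^2+1$.

*Proof.* We show that every vertex link is a disc.

In the link of $Q$, each edge $BC$ of the path from Lemma 5 contributes a quadrilateral with opposite sides $bb'$ and $cc'$. These quadrilaterals form a strip, which is a disc.

Now let $C$ have endpoints $x,x'$. The link $\Gamma$ of the edge $xx'$ in $M$ arises from the link of $C$ in $K$ by expanding each vertex $B$ into an edge. If two squares are next to $B$, they are joined to different endpoints of $B$, by (Q1). Hence $\Gamma$ is a path. The tetrahedra containing $xx'$ therefore contribute a disc to the link of $x$, namely the cone from $x'$ over $\Gamma$.

The remaining tetrahedra at $x$ contribute the triangles $[Q,b,b']$ for those $\{Q,B,C\}$ in which $x$ is the endpoint of $C$ nearer to $Q$. Each is attached along the two consecutive edges $Qb,bb'$ of $\Gamma$. By (Q1), each $B$ occurs in at most one of these triangles. So they are attached along edge-disjoint boundary arcs, and the result is still a disc. The argument for the endpoints of the $B$'s is symmetric.

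Thus $\partial M$ is a closed surface containing every vertex. Each interval, regarded as an edge of $M$, has a path as its link and so lies in exactly two boundary triangles. By (2), the boundary triangles containing no interval are $[Q,b',c]$ and $[Q,b,c']$, two for each triangle of $K$.

It follows that $\partial M$ is connected, because $K$ is, and that it has $10s^2+8s^3$ triangles. Hence
$$\chi(\partial M)=11s^2-\tfrac12(10s^2+8s^3)=6s^2-4s^3 ,$$
which gives the stated genus. ∎

### 3.3 The embedding

Let $\psi:[-1,4s-1]\to\mathbb R$ be the piecewise linear interpolant of the values
$$\psi(t)=t^2\ \text{ at endpoints of the }B\text{'s},\qquad \psi(T)=T^2-1\ \text{ at odd integers}.$$
On $[2k-1,2k+1]$, the function $\psi(t)-4kt+4k^2$ vanishes at both ends and equals $(t-2k)^2$ at the other nodes. Those nodes are within $\eta$ of $2k$. Hence
$$\psi(t)-4kt\ \text{ is $2\eta$-Lipschitz on }[2k-1,2k+1].\tag{3}$$

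Define vectors in $\mathbb R^4$ by
$$\mathbf a_Q=(\lambda,T,T^2,1),\qquad \mathbf b(t)=(0,t,\psi(t),1),\qquad \mathbf c(\xi)=(\xi,0,1,0),$$
where $(T,\lambda)$ is the centre of $Q$. Assign $\mathbf a_Q$ to the vertex $Q$ of $M$, assign $\mathbf b(t)$ to an endpoint $t$ of a $B$, and assign $\mathbf c(\xi)$ to an endpoint $\xi$ of a $C$.

**Lemma 7.** A vector in $\mathbb R^4$ has at most one expression as a nonnegative combination of these vertex vectors whose support is a simplex of $M$.

*Proof.* The maps $\mathbf b$ and $\mathbf c$ are affine on each interval. So every such combination has the form
$$X=\alpha\,\mathbf a_Q+\beta\,\mathbf b(t)+\gamma\,\mathbf c(\xi),\qquad\alpha,\beta,\gamma\ge0,\tag{4}$$
where $(t,\xi)$ is in a box at a corner of $Q$, and is on its $Q$-front if $\alpha>0$. For $X=(x_1,x_2,x_3,x_4)$ put, when defined,
$$P=x_2/x_4,\qquad Z=x_3-x_4\psi(P),\qquad L=x_1/Z .$$
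These quantities depend only on $X$.

Suppose $\alpha>0$. Then $x_4>0$, $P=(\alpha T+\beta t)/(\alpha+\beta)$ and $Z=\tilde\alpha+\gamma$, where
$$\tilde\alpha=\alpha+\alpha\bigl(\psi(T)-\psi(P)\bigr)+\beta\bigl(\psi(t)-\psi(P)\bigr).$$
Since $\alpha(T-P)+\beta(t-P)=0$, (3) gives
$$|\tilde\alpha-\alpha|\le4\eta\alpha|T-P|\le8\eta\alpha.$$
Thus $Z>0$ and
$$L=\frac{\tilde\alpha\tilde\lambda+\gamma\xi}{\tilde\alpha+\gamma},\qquad\text{where }\ \tilde\lambda=\frac{\alpha\lambda}{\tilde\alpha},\qquad|\tilde\lambda-\lambda|\le\frac{2s\cdot8\eta}{1-8\eta}<\frac14 .$$
With $\sigma,\tau$ as in (Q1), we conclude that
$$\sigma(P-t)>0,\qquad\tau(L-\xi)>0.\tag{5}$$
Moreover, $(P,L)$ is within $5/4$ of the corner used in (4), and within $1+\eta$ of the centre of $Q$.

Now compare (4) with a second expression for $X$, written with primes.

*Case 1: $\alpha=\alpha'=0$.* The coordinates of $X$ determine in turn $\beta$, then $t$ if $\beta>0$, then $\gamma$, then $\xi$ if $\gamma>0$. The intervals on each axis are disjoint, so the two expressions agree.

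*Case 2: $\alpha>0=\alpha'$.* Then $\beta'=x_4>0$, $\gamma'=Z>0$ and $(P,L)=(t',\xi')$. This point lies in a box. Distinct corners are at distance at least $2$, so that box is at the corner used in (4). Now (5) contradicts (Q3).

*Case 3: $\alpha,\alpha'>0$ and $Q=Q'$.* Subtract $\min(\alpha,\alpha')\,\mathbf a_Q$ and apply Case 1 or Case 2.

*Case 4: $\alpha,\alpha'>0$ and $Q\ne Q'$.* The point $(P,L)$ is within $1+\eta$ of both centres. So the squares are diagonal neighbours, and $(P,L)$ is within $\eta$ of their common corner. Both expressions must therefore use this corner, and $(\sigma',\tau')=(-\sigma,-\tau)$. Adding the two instances of (5) gives $\sigma(t'-t)>0$ and $\tau(\xi'-\xi)>0$. This again contradicts (Q3). ∎

*Proof of Theorem 2.* Every vertex vector satisfies $x_2^2=x_3x_4$ and $x_3+x_4>0$. Rescale each to lie in the affine 3-space $x_3+x_4=1$. By Lemma 7 this embeds $M$, with its vertices on the cylinder $x_2^2+(x_3-\frac12)^2=\frac14$.

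Choose affine coordinates $(x,y,z)$ in which this cylinder is $y^2+z^2=1$. For small $\delta>0$, move each vertex $(x,y,z)$ to
$$\bigl(x,\;y\sqrt{1-\delta^2x^2},\;z\sqrt{1-\delta^2x^2}\bigr).$$
By stability, $M$ remains embedded. Multiplying the first coordinate by $\delta$ now puts every vertex on the unit sphere. By Lemma 6, $\partial M$ is the required surface. ∎

## 4. A surface with one cusp

An inscribed surface consists of ideal triangles, so its angles are all zero. We will supply the missing $2\pi$ at each vertex by attaching a copy of the following surface, which we call a *cap*. Use coordinates $X=(X_1,X_2,X_3)$, and put $v=(0,0,0)$ and $\omega=(1,0,0)$.

**Proposition 8.** For every integer $h\ge3$ and every $\varphi>0$ there is a polyhedral surface of genus $h$ with the following properties.

1. It has $v\omega$ as an edge. It has exactly $10h-6$ vertices other than $\omega$, all in the open ball; we call these *finite*.
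2. All vertices other than $v,\omega$ have $X_2>0$. The two triangles at $v\omega$ lie on opposite sides of the plane $X_3=0$, and each makes an angle less than $\varphi$ with the plane $X_2=0$.
3. The angle sum is $2\pi$ at every finite vertex. The vector of these angle sums, as a function of the positions of the vertices other than $v,\omega$, has surjective differential.

*Proof.* Let $w=(0,\frac12,0)$, and let $D$ be the triangle $vw\omega$. A *roof* is the piecewise linear graph obtained by triangulating $D$, with no new boundary vertices, and lifting each interior vertex vertically to a *peak* with $X_3>0$. An interior edge of a roof is *bent* if its two triangles are not coplanar.

**Step 1: three ideal peaks.** Let $q$ be the point of the upper unit hemisphere above an interior point $q^\circ$ of $D$. Take $q^\circ$ so close to the midpoint of $v\omega$ that the plane $vq\omega$ makes an angle less than $\varphi$ with $X_2=0$. Start with the roof whose only peak is $q$.

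If we add a peak $p$ on the hemisphere above the triangle $vq^\circ\omega$, the angle sum of the roof at $v$ becomes
$$f(p)=\angle wvq+\angle qvp+\angle pv\omega .$$
Let $\beta\in(0,\pi/2)$ be the elevation of $q$ seen from $v$. Let $\alpha_1,\alpha_2$ be the parts into which $vq^\circ$ divides the angle of $D$ at $v$. Then
$$\cos\angle wvq=\cos\beta\cos\alpha_1,\qquad\cos\angle qv\omega=\cos\beta\cos\alpha_2 .$$
These cosines have positive sum, since $\alpha_1+\alpha_2<\pi$. Hence $f(q)<\pi$. If instead $p$ is vertically above $v$, then
$$f(p)=\angle wvq+(\pi/2-\beta)+\pi/2>\pi.$$

Apply the intermediate value theorem on segments from $v$ to interior points of $vq^\circ\omega$ tending to $q^\circ$. This gives solutions of $f(p)=\pi$ above the interior of $vq^\circ\omega$. Their projections accumulate only in the open segment $vq^\circ$, so the planes $vqp$ tend to a vertical plane. We can therefore choose a solution $p_v$ for which the edge $vq$ is bent.

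The interior of the triangle $vq\omega$ is in the open ball, so $p_v$ is strictly above its plane. This has three consequences:

- the three edges at $p_v$ are bent;
- the plane $vp_v\omega$ makes an angle less than $\varphi$ with $X_2=0$;
- $df\ne0$ at $p_v$, because the directions from $v$ to $q,p_v,\omega$ are linearly independent.

In the same way, choose a peak $p_w$ above the interior of $wq^\circ\omega$ so that the angle sum at $w$ is $\pi$ and has nonzero differential with respect to $p_w$. The edge $wq$ and the edges at $p_w$ can again be taken bent. The argument applies after moving $w$ to the origin by an isometry preserving the half-space $X_3>0$, since such an isometry preserves vertical lines.

**Step 2: more peaks, pushed outside the ball.** Add $h-3$ further peaks on the hemisphere, one at a time. Put each above the interior of a triangle whose vertices are $\omega$ and two peaks, starting with $\omega qp_v$. Choose each generically, so that all edges of the three new triangles are bent. The triangles at $v$ and $w$ do not change.

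The sum of the degrees of the peaks was $11$, and each addition increases it by $5$. It is now $5h-4$. All interior edges are bent, except possibly $q\omega$ when $h=3$.

Move all peaks other than $p_v,p_w$ slightly outside the sphere. By the implicit function theorem, small adjustments of $p_v,p_w$ keep the angle sums at $v,w$ equal to $\pi$. Then slide $p_v$ and $p_w$ along the rays from $v$ and $w$, respectively, until they too are slightly outside the sphere. This does not change those angle sums. The lines $vp_v$ and $q\omega$ are not coplanar, so when $h=3$ we can choose the slide to make $q\omega$ bent as well.

All these motions can be arbitrarily small, so the open conditions obtained above persist.

**Step 3: folding the peaks into tubes.** For a peak $p$, put
$$N=\sqrt{|p|^2-1},\qquad\Phi_p(X)=X\cdot p+NX_3-1,\qquad W_p=\{\Phi_p=0\}.$$
We have $\Phi_p(p)=N^2+Np_3>0$. As the motions of Step 2 tend to zero, $\Phi_p(y)$ has a negative limit for every other roof vertex $y$. So $W_p$ cuts each edge $py$ at a point $r=p+t(y-p)$, where $t/N$ has a finite positive limit. Since $p\cdot(p-y)$ also has a positive limit, for small enough motions we get
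$$|r|^2=1+N^2-2t\,p\cdot(p-y)+t^2|p-y|^2<1.$$
Call these points $r$ *rim vertices*.

Remove from the roof the small, disjoint neighbourhoods $\{\Phi_p>0\}$ of the peaks. Take what remains together with its mirror image in $X_3=0$. Join each side of each hole to its mirror image by a vertical trapezoid.

Since the roof is a graph, the result is an embedded surface. It is the double of a disc with $h$ holes, so it has genus $h$. Its faces are convex polygons, which we triangulate by diagonals. Its finite vertices are $v$, $w$ and $2(5h-4)$ rim vertices, counting mirror images. Properties 1 and 2 hold, and $\theta_v=\theta_w=2\pi$.

Consider Minkowski space, with form $X\cdot Y-X_0Y_0$. The vectors $(1,p)$ and $(0,0,0,N)$ both have squared norm $N^2$. Their sum is a spacelike normal to $W_p$. Thus the hyperbolic reflection $R$ in $W_p$ takes $(1,p)$ to $-(0,0,0,N)$. It therefore takes lines through $p$ to vertical lines.

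At an upper rim vertex $r\in W_p$, the four sides have the following unit tangent vectors: $e_1$ along the remaining roof edge, $e_2$ vertically down, and $f_1,f_2$ along the rim. The vector $e_1$ points into $\{\Phi_p<0\}$. So $Re_1$ is vertical and points into $\{\Phi_p>0\}$, that is, upward. Hence
$$e_2=-Re_1,\qquad Rf_j=f_j.\tag{6}$$
It follows that $\angle(e_1,f_j)+\angle(e_2,f_j)=\pi$ for $j=1,2$, and so $\theta_r=2\pi$. The lower rim vertices are symmetric.

**Step 4: surjectivity.** Move one rim vertex $r$ with velocity $\delta$ tangent to $W_p$, and apply Lemma 4. By (6), the two inward normals to the side $f_j$ have the form $\nu$ and $-R\nu$. Hence $\kappa_{f_j}=0$.

If $\nu_1,\nu_2$ are the inward normals to $e_1$, then those to $e_2$ are $R\nu_1,R\nu_2$. Hence
$$\kappa_{e_1}=\kappa_{e_2}=\langle\delta,\nu_1+\nu_2\rangle.$$
The vector $\nu_1+\nu_2$ is nonzero because the roof edge is bent. It is orthogonal to $e_1$, which is transverse to $W_p$, so it is not normal to $W_p$. We may therefore choose $\delta$ with $\langle\delta,\nu_1+\nu_2\rangle=1$.

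Then $\dot\theta_r=\coth\ell_{e_1}+\coth\ell_{e_2}$. The only other possible nonzero derivatives are $-1/\sinh\ell_{e_i}$, at the far ends of these two sides. Choose one such motion for each upper and lower rim vertex. Since $\coth\ell>1/\sinh\ell$, the resulting square Jacobian of the rim angle sums is strictly diagonally dominant, and so it is invertible.

We can also move $p_v$ or $p_w$ and repeat Step 3. This moves the rim vertices smoothly and keeps their angle sums equal to $2\pi$. It changes $\theta_v$ and $\theta_w$ independently, with nonzero derivatives. Together these motions prove property 3. ∎

## 5. Proof of Theorem 3

Call an embedded 2-complex in $\mathbb H^3$ *regular* if all its angle sums are $2\pi$ and the map from vertex positions to angle sums has surjective differential. The complex need not be a surface. We will attach caps along edges and then use the following lemma to separate the sheets.

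**Lemma 9.** Let an edge $ab$ of a regular complex lie in exactly four triangles $aby_1,\dots,aby_4$. Suppose a plane through $ab$ strictly separates $y_1,y_2$ from $y_3,y_4$. Form a new abstract complex by replacing $aby_i$ with $amy_i$ and $mby_i$, for $i=1,2$, where $m$ is a new vertex. This complex has regular embedded realizations arbitrarily close to the position in which the old vertices are unchanged and $m$ is the midpoint of $ab$.

*Proof.* At that position all angle sums are $2\pi$. Call a motion *old* if it moves the old vertices and keeps $m$ at the midpoint of $ab$. Old motions keep $\theta_m=2\pi$. By regularity, they realize every first-order variation of the other angle sums.

Let $\nu_1,\nu_2$ be the inward unit normals to $ab$ at $m$ in the first two triangles. They point to the same side of the separating plane, so $\nu_1+\nu_2\ne0$. By Lemma 4, moving $m$ alone with velocity $\delta$ gives
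$$\dot\theta_m=(\coth\ell_{am}+\coth\ell_{mb})\,\langle\delta,\nu_1+\nu_2\rangle .$$
So the new angle-sum map has surjective differential. The nearby positions with all angle sums $2\pi$ therefore form a manifold $\mathcal N$.

Choose $\delta\ne0$ orthogonal to both $ab$ and $\nu_1+\nu_2$. Rotate the separating plane slightly about $ab$ and change the sign of $\delta$ if necessary, so that $\delta$ points strictly to the side of $y_1,y_2$. Adding a suitable old motion to $\delta$ gives a tangent vector to $\mathcal N$.

Follow a curve in $\mathcal N$ with this tangent, and move the plane smoothly so that it still contains $a$ and $b$. For small positive time, $m,y_1,y_2$ are strictly on one side and $y_3,y_4$ are strictly on the other. So the four new triangles meet $aby_3$ and $aby_4$ only in common vertices. Every other pair of triangles already met exactly in its common face at time zero, and continues to do so by stability. ∎

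Let $S$ be an inscribed surface with $n$ vertices and genus $g_0$. Choose integers $h_u\ge3$, indexed by the vertices $u$ of $S$, with $\sum_u h_u=g-g_0$.

**Choosing edges.** Call an edge at $u$ *exposed at $u$* if some plane containing it has all the remaining neighbours of $u$ strictly on one side.

All neighbours of $u$ lie strictly on one side of the tangent plane to the sphere at $u$. Projection from $u$ onto a parallel plane therefore maps the link of $u$ to a simple closed polygon. Each vertex of the convex hull of this polygon gives an exposed edge, so at least three edges are exposed at $u$. Any $k$ vertices thus have at least $3k/2$ exposed edges between them.

By Hall's theorem we can choose pairwise distinct edges $e_u=uu^*$, with $e_u$ exposed at $u$. Let $H_u$ be a corresponding plane, and call the side containing the remaining neighbours of $u$ *negative*. Choose $\varphi>0$ smaller than every hyperbolic angle between an $H_u$ and the plane of a triangle at $e_u$. For each $u$, fix a cap from Proposition 8 with parameters $h_u$ and $\varphi$.

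**Placing the caps.** For $0<\rho<1$, the scaled surface $\rho S$ lies in $\mathbb H^3$. Let $J_u$ be a hyperbolic isometry that takes

- $v=0$ to $\rho u$;
- a point $\omega_u$ of the positive $X_1$-axis to $\rho u^*$;
- the half-space $X_2>0$ to the positive side of $\rho H_u$.

As $\rho\to1$, the length of $\rho e_u$ tends to infinity, so $\omega_u\to\omega$.

In the cap for $u$, replace $\omega$ by $\omega_u$, and allow a small perturbation of the vertices other than $v$ and $\omega_u$. By stability the cap is still embedded. Let $G_u$ be its image under $J_u$. Form the abstract complex $Y$ by attaching each $G_u$ to $\rho S$ along $\rho e_u$. The vertices of $Y$ correspond bijectively to the finite vertices of all the caps, with $\rho u$ corresponding to the vertex $v$ of its own cap.

**Solving the angle equations.** Let $\Theta_\rho$ be the vector of angle sums of $Y$. We regard it as a function of the perturbations, measured before applying the $J_u$, in a fixed small neighbourhood of $0$. As $\rho\to1$, its contributions behave as follows.

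- The angles of $\rho S$ do not depend on the perturbations, and they tend to $0$.
- The angles of a cap at its finite vertices converge in $C^1$ to the corresponding angles with $\omega$ in place of $\omega_u$.
- The angles of a cap at $\omega_u$ tend to $0$ in $C^1$. Indeed, the other vertices stay in a compact subset of $\mathbb H^3$, and moving one of them at unit speed turns its direction from $\omega_u$ at rate at most $1/\sinh d$, where the distance $d$ tends to infinity.

Thus $\Theta_\rho$ converges in $C^1$ to the product of the angle-sum maps of the caps. By property 3 and the inverse function theorem, for $\rho$ close to $1$ there are perturbations at which all angle sums are $2\pi$ and $d\Theta_\rho$ is surjective. These perturbations can be chosen to tend to $0$ as $\rho\to1$. We use them from now on.

**$Y$ is embedded for $\rho$ close to $1$.** The vertices of $G_u$ other than $\rho u^*$ stay at bounded hyperbolic distance from $\rho u$. Hence they converge to $u$ in the Euclidean metric. Also, by property 2, $G_u$ meets the closed negative side of $\rho H_u$ only in $\rho e_u$.

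Let $F$ be a triangle of $S$.

- If $u\in F$, then $\rho F$ lies in that closed negative side, so $G_u\cap\rho F\subset\rho e_u$.
- If $u^*\in F$ and $u\notin F$, some plane through $u^*$ strictly separates $u$ from the other two vertices of $F$. Hence $G_u\cap\rho F=\{\rho u^*\}$ for $\rho$ close to $1$.
- Otherwise $F$ is disjoint from $e_u$, so $G_u$ and $\rho F$ are disjoint for $\rho$ close to $1$.

Now let $u\ne x$ be vertices of $S$. Since $e_u\ne e_x$, there are three cases up to symmetry.

- If $e_u\cap e_x=\emptyset$, then $G_u$ and $G_x$ are disjoint for $\rho$ close to $1$.
- If $u^*=x^*$, some plane through this point strictly separates $u$ from $x$. Hence $G_u\cap G_x=\{\rho u^*\}$ for $\rho$ close to $1$.
- If $u^*=x$, then $u$ is a neighbour of $x$ other than $x^*$, so it is strictly on the negative side of $H_x$. For $\rho$ close to $1$, all vertices of $G_u$ except $\rho x$ are then strictly on the negative side of $\rho H_x$. Hence $G_u\cap G_x=\{\rho x\}$.

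So $Y$ is embedded, and it is regular.

**Separating the sheets.** The edge $\rho e_u$ lies in exactly four triangles. Measure angles around this edge so that the positive side of $\rho H_u$ is $(0,\pi)$. For $\rho$ close to $1$, the two triangles of $G_u$ have angular positions in $(0,\varphi)$ and $(\pi-\varphi,\pi)$. The two triangles of $\rho S$ have positions $\pi+\mu_1$ and $\pi+\mu_2$, with $\varphi<\mu_1<\mu_2<\pi-\varphi$. The plane through the edge at angle $(\mu_1+\mu_2)/2$ therefore has one triangle of $G_u$ and one of $\rho S$ on each side.

Fix such a $\rho$, and apply Lemma 9 to the $n$ edges $\rho e_u$ in turn. At an edge not yet treated, each step only replaces triangles by subtriangles and perturbs them slightly. So the separation hypothesis there persists.

Topologically, each step slits the main surface and $G_u$ along their common edge, and glues the two lips of one slit to those of the other. This is a connected sum. The final complex is therefore an embedded closed connected surface of genus $g_0+\sum_u h_u=g$, with every angle sum equal to $2\pi$. Its number of vertices is
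$$\sum_u(10h_u-6)+n=10(g-g_0)-5n .$$
This proves Theorem 3, and completes the proof of Theorem 1. ∎

## 6. A remark on genus three

Grünbaum and Shephard [GS] found a polyhedral surface $S$ of genus $3$, with $12$ vertices and $32$ triangles, on whose vertices the tetrahedral rotation group acts transitively; see [L, Theorem 1.2]. Centre it at the origin and scale it to be inscribed.

By symmetry, all hyperbolic angle sums of $\rho S$ are equal. Their common value tends to $32\pi/12>2\pi$ as $\rho\to0$, and to $0$ as $\rho\to1$. So some $\rho S$ is a hyperbolic origami surface, and $V(3)\le12$.
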